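\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\bka}[1]{\langle #1\rangle}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\Q}{\mathcal Q}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\Z}{\mathcal Z}
\newcommand{\JL}{\mathbf{JL}}
\newcommand{\Mod}{\mathrm{Mod}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Local Dynamics Near NLS Multi-Solitons\\ with Large Radiation and Long-Range Nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
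\maketitle

\begin{abstract}
Consider branches of NLS solitons, stable or unstable, whose linearized operators have no imaginary eigenvalues or threshold resonances beyond those due to symmetry. We prove that an $H^1$ solution either leaves an $L^p$ neighbourhood of the sums of $n$ separating solitons, or converges in $L^p$ to such a sum. No symmetry or spatial decay is required, and the radiation may have arbitrarily large mass and energy. The result holds in every dimension $N\ge2$ for nonlinearities that are defocusing near zero, however low the power, and for $N\ge3$ for all nonlinearities that are mass-supercritical near zero. The proof uses an interaction Morawetz inequality in which the solitons are point masses. It needs no dispersive estimate for the linearized flow.
\end{abstract}

\section{Introduction}

\subsection{Nonlinear Schr\"odinger equation and solitons}

We study the equation
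\begin{equation}\label{NLS}
i\partial_tu+\Delta u+g(u)=0,\qquad u(0)=u_0\in H^1(\R^N),\qquad N\ge2,
\end{equation}
where $g(u)=f(|u|^2)u$ with $f$ real. The map $g$ is $C^1$ on $\C\simeq\R^2$, is $C^2$ away from zero, and satisfies
\begin{equation}\label{Nonlin}
g(0)=g'(0)=0,\qquad |g''(u)|\lesssim|u|^{m_1-2}+|u|^{m_2-2},\qquad 1<m_1\le m_2<2^*-1.
\end{equation}
Here $2^*=\frac{2N}{N-2}$, with $2^*=\infty$ if $N=2$. Lowering $m_1$ if necessary, we take $m_1\le2$. Put
\[
p=m_2+1,\qquad G(u)=\int_0^{|u|}g(s)\,ds,\qquad h(s)=sg(s)-2G(s).
\]
The problem is locally well posed, with uniqueness in $L^\infty_tH^1$, and the lifespan $T_{\max}$ is infinite if the $H^1$ norm stays bounded \cite{Caz}. The conserved quantities are
\[
M(u)=\int|u|^2,\qquad P(u)=\im\int\bar u\nabla u,\qquad E(u)=\frac12\int|\nabla u|^2-\int G(u).
\]
A positive solution of
\begin{equation}\label{Sol}
\Delta\phi_\omega-\omega\phi_\omega+g(\phi_\omega)=0
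\end{equation}
generates a family of moving \emph{solitons}, with profiles $\T_{\theta,\xi,y}\phi_\omega$, where
\[
(\T_{\theta,\xi,y}v)(x)=e^{i\theta+i\xi\cdot(x-y)}v(x-y).
\]

Combet, Tsai and Zwiers \cite{CTZ} proved that a solution starting near an unstable branch of solitons either escapes from it or converges to it. They treat one soliton without translations, a perturbation small in $H^1\cap L^1$, and powers $m_1$ in a range above the Strauss exponent. They leave open whether this is optimal, and whether one can work in $H^1$. Such restrictions come from treating the radiation as a perturbation of a linear wave. That approach cannot reach the long-range powers $m\le1+\frac2N$, for which even small solutions are not asymptotically free \cite{Barab}. We show that the dichotomy does not depend on it.

Section \ref{Sec-Ass} states the assumptions and results, and Section \ref{Sec-Context} compares them with earlier work. Section \ref{Sec-Decomp} sets up the decomposition. Sections \ref{Sec-Conv} and \ref{Sec-Esc} treat convergence and escape, and Section \ref{Sec-Ex} verifies the assumptions in an example.

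\subsection{Assumptions \& Main Result}\label{Sec-Ass}

Fix a compact set $\I\subset(0,\infty)$ and a neighbourhood $\I'\subset(0,\infty)$ of $\I$ that is a finite union of compact intervals.

\begin{enumerate}
\item For $\omega\in\I'$ there is a positive radial solution $\phi_\omega$ of \eqref{Sol}. The map $\omega\mapsto e^{\kappa_0|x|}\phi_\omega\in L^\infty$ is $C^1$ for some $\kappa_0>0$, and $\int\phi_\omega\partial_\omega\phi_\omega\ne0$. Either sign is allowed.

\item Let $\omega\in\I'$, and let $\JL_\omega$ be the linearized operator of Section \ref{Sec-Lin}. Suppose that $\JL_\omega\psi=i\lambda\psi$ with $\lambda\in\R$, $\psi\in H^1_{loc}(\R^N;\C^2)$, $\nabla\psi\in L^2$ and, if $N\ge3$, $\psi\in L^{2^*}$. Then $\psi$ belongs to
\[
\Z_\omega=\operatorname{span}_\C\{(0,\phi_\omega),\ (\partial_1\phi_\omega,0),\dots,(\partial_N\phi_\omega,0)\}.
\]
For $|\lambda|\ne\omega$ the equation forces $\psi\in L^2$, and for $|\lambda|=\omega$ a nonzero $\psi$ is an eigenfunction or a resonance. So this is the spectral hypothesis of \cite{CTZ} on the imaginary axis, in the space of all functions. Eigenvalues off that axis are unrestricted.

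\item One of the following holds at small amplitudes:
\begin{enumerate}
\item[(a)] $h\le0$ on some interval $[0,s_0]$, $s_0>0$;
\item[(b)] $N\ge3$, and $|g(s)|\lesssim s^m$ on $[0,1]$ for some $m>1+\frac4N$.
\end{enumerate}
If $g$ is a sum of powers with lowest term $c|u|^{m-1}u$, then (a) holds for $c<0$ and \emph{every} $m>1$. For $N\ge3$, every smooth $f$ satisfies (b).
\end{enumerate}

Write $\bka x=\sqrt{1+|x|^2}$, and set
\[
\kappa=\tfrac1{10}(m_1-1)\kappa_0,\qquad w=e^{-\kappa\bka x},\qquad\norm v_{loc}=\norm{wv}_{L^2}.
\]
Given $n$ and $K$, let
\[
\mathcal M(D)=\Big\{\sum_{k=1}^n\T_{\theta_k,\xi_k,y_k}\phi_{\omega_k}:\ \omega_k\in\I,\ |\xi_k|\le K,\ |y_k-y_l|\ge D\text{ for }k\ne l\Big\}.
\]

\begin{theorem}\label{Thm-Main}
Let $N\ge2$, and let Assumptions 1--3 hold. For all $n\ge1$ and $K\ge1$ there is $\delta>0$ with the following property. Put $D(t)=\delta^{-1}+\frac2\kappa\log\bka t$. If $\norm{u_0}_{H^1}\le K$, then either:
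\begin{enumerate}
\item {\bf (escape case)} $\dist_{L^p}\big(u(t),\mathcal M(D(t))\big)\ge\delta$ for some $t\in[0,T_{\max})$; or
\item {\bf (convergence case)} $T_{\max}=\infty$, and there are $C^1$ parameters such that
\[
u(t)=\sum_{k=1}^n\T_{\theta_k(t),\xi_k(t),y_k(t)}\phi_{\omega_k(t)}+\e(t),\qquad\lim_{t\to\infty}\norm{\e(t)}_{L^q}=0\quad(2<q<2^*).
\]
If $N\ge3$, then $\omega_k(t)$ and $\xi_k(t)$ have limits $\omega_k^+$ and $\xi_k^+$, $y_k(t)/t\to2\xi_k^+$, and
\[
\int_0^\infty\!\!\int w(x-y_k(t))\big(|\nabla\e|^2+|\e|^2\big)\,dx\,dt<\infty .
\]
Under Assumption 3(b), $e^{-it\Delta}\e(t)$ also converges in $L^2$.
\end{enumerate}
\end{theorem}

The remainder $\e$ need not be small in $L^2$ or in $H^1$, and the limiting velocities need not be distinct. For small perturbations of one soliton, escape can be detected locally, as in \cite{CTZ}. Define
\[
d(u)=\inf\big\{\norm{\T_{\theta,\xi,y}^{-1}u-\phi_\omega}_{loc}:\ \theta\in\R,\ \xi,y\in\R^N,\ \omega\in\I'\big\}.
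\]

\begin{theorem}\label{Thm-One}
Under the same assumptions there are $\bar\alpha,C>0$ such that, if $\omega_0\in\I$ and $\norm{u_0-\phi_{\omega_0}}_{H^1}\le\alpha\le\bar\alpha$, then either:
\begin{enumerate}
\item $d(u(T_{exit}))\ge2\alpha$ at some time $T_{exit}<T_{\max}$; or
\item the convergence case of Theorem \ref{Thm-Main} holds with $n=1$, and for all $t\ge0$
\[
\norm{\e(t)}_{H^1}+|\omega_1(t)-\omega_0|+|\xi_1(t)|\le C\alpha .
\]
\end{enumerate}
If $\phi_{\omega_0}$ is orbitally stable, the convergence case of Theorem \ref{Thm-Main} holds on a whole $H^1$ neighbourhood of it.
\end{theorem}

For the following unstable branches, both theorems are unconditional.

\begin{proposition}\label{Prop-Ex}
Let $N=3$ and $g(u)=|u|^2u-|u|^{m-1}u$ with $1<m<3$. There is $\omega_*$ such that Assumptions 1--3 hold for every $\I'\subset(\omega_*,\infty)$.
\end{proposition}

\subsection{Context and Importance}\label{Sec-Context}

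Asymptotic stability for NLS goes back to Soffer--Weinstein \cite{SW} and Buslaev--Perelman \cite{BP}. The results closest to ours are of four kinds.
\begin{enumerate}
\item Low powers and localized data.

Small solitons are treated down to the Strauss exponent by Kirr, M{\i}zrak and Zarnescu (see \cite{KM}), and large ones in \cite{CTZ}. These are short-range results.

\item One soliton in the energy space.

See \cite{GNT,Bam,Cuc} for stable solitons and \cite{Bec,NS}, following \cite{Sch}, for the cubic equation in $\R^3$. These proofs use Strichartz estimates for a linearized flow. They need a small perturbation and a power of at least $1+\frac4N$ near zero.

\item Several solitons.

Perelman \cite{Per} and Rodnianski--Schlag--Soffer \cite{RSS} prove asymptotic stability for small localized perturbations and short-range nonlinearities. Martel--Merle--Tsai \cite{MMT} prove orbital stability in $H^1$ under conditions on $f$ and the velocities. Under our assumptions, Theorem \ref{Thm-Main} turns any such orbital result, with linearly separating solitons, into an asymptotic one.

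\item Virial methods on the line.

Kowalczyk--Martel--Mu\~noz \cite{KMM}, Martel \cite{Mar} and Cuccagna--Maeda \cite{CM} reach low powers in dimension one. See the survey \cite{Ger}.
\end{enumerate}
We know of no earlier convergence theorem for moving solitons of \eqref{NLS} with a long-range nonlinearity in dimension $N\ge2$, even for one soliton and a small perturbation.

We borrow several ideas. The virial estimate at a large scale $A$ comes from \cite{KMM}. Closing it by spectral information is the strategy of \cite{CM,CDM}, which use Kato smoothing. We use instead a compactness argument, in the spirit of Agmon \cite{Agm} and of the Liouville theorems of Martel--Merle \cite{MM}. Our functional combines the Morawetz action of Lin--Strauss \cite{LS} with the interaction action of \cite{CKSTT}. Visciglia \cite{Vis} used the latter to prove $L^q$ decay for all subcritical defocusing powers, without solitons. Time-dependent weights in the plane go back to Nakanishi \cite{Nak}.

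The main new step is to put the solitons into the interaction functional as point masses. The mass and momentum that a soliton exchanges with the radiation then cancel to leading order. The remaining error is local and \emph{independent of $A$}, whatever the size of the radiation.

The results have limits. We keep the spectral assumption, so internal modes are excluded, and we obtain no rate. For $N=2$ we do not prove that the parameters converge. For sums of powers in dimension $N\ge3$, Assumption 3 omits only a focusing lowest term with $m\le1+\frac4N$. When $m<1+\frac4N$ such a term produces arbitrarily small solitons, so convergence in $L^q$ cannot be expected.

\section{Decomposition and Algebraic Relations}\label{Sec-Decomp}

We first prove the only linear estimate that we need. We then decompose the solution, and derive the equations for the parameters and for the exchange of mass and momentum. Constants may depend on $g$, $\I$, $\I'$, $n$ and $K$, but not on $t$ or $\delta$, nor on $A$ unless we say so. By $o(1)$ we mean a quantity that tends to zero with $\delta$. We write $\bka{v_1,v_2}=\re\int v_1\bar v_2$.

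\subsection{Linearized Operator}\label{Sec-Lin}

Let $\mathcal N(a,z)=g(a+z)-g(a)-g'(a)z$. For $|a|\lesssim1$, \eqref{Nonlin} gives
\begin{equation}\label{Point}
\begin{aligned}
|g'(a+z)-g'(z)|&\lesssim|a|^{m_1-1}(1+|z|^{m_2-1}),\\
|g(a+z)-g(a)-g(z)|&\lesssim|a|^{m_1-1}(|z|+|z|^{m_2}),\\
|\mathcal N(a,z)|&\lesssim|z|^{m_1}+|z|^{m_2},\\
|a|\,|\mathcal N(a,z)|&\lesssim|a|^{m_1-1}(|z|^2+|z|^p).
\end{aligned}
\end{equation}
The second bound is the integral of the first. For the others, use Taylor's formula when the increment is less than half the base point in modulus, and the bounds on $g$ and $g'$ otherwise.

Since $\phi>0$ and $\Delta\phi=O(\phi)$, the Harnack and gradient estimates give $|\nabla\phi|\lesssim\phi$. By interior elliptic estimates, $\nabla^2\phi$ and $\nabla\partial_\omega\phi$ are $O(e^{-\kappa_0|x|})$. All these functions, and $\phi^{m_1-1}$, are $O(w^8)$ even after multiplication by a polynomial.

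Let $\mathcal L_\omega=-\Delta+\omega-g'(\phi_\omega)$. Identifying $v$ with $(\re v,\im v)$, the operator $-i\mathcal L_\omega$ becomes
\[
\JL_\omega\psi=(L_-\psi_2,\,-L_+\psi_1),\qquad L_-=-\Delta+\omega-f(\phi^2),\quad L_+=L_--2\phi^2f'(\phi^2).
\]
It vanishes on $\Z_\omega$, and
\begin{equation}\label{Jordan}
\JL_\omega(\partial_\omega\phi,0)=(0,\phi),\qquad\JL_\omega(0,x_j\phi)=(-2\partial_j\phi,0).
\end{equation}
Let $\Z_\omega^g$ be the span of $\Z_\omega$, $(\partial_\omega\phi,0)$ and the $(0,x_j\phi)$. By parity and Assumption 1,
\begin{equation}\label{Inj}
\Pi_\omega\psi:=\Big(\int\psi\,\phi_\omega,\ \int\psi\,\nabla\phi_\omega\Big)\quad\text{is injective on }\Z^g_\omega .
\end{equation}

For $A\ge1$ let $\chi_A(x)=x/\bka{x/A}$ and $H_A=\nabla\chi_A$. We drop the index $A$ when it is clear. With $\varrho=\bka{x/A}$, the even symmetric matrix $H$ has eigenvalue $\varrho^{-3}$ in the radial direction and $\varrho^{-1}$ in the others. Thus $0<H_A\le\mathrm{Id}$, and $H_A$ increases to $\mathrm{Id}$ with $A$. Also
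\begin{equation}\label{Bilap}
\begin{aligned}
\dv\chi&=(N-1)\varrho^{-1}+\varrho^{-3},\\
-\Delta\dv\chi&=A^{-2}\big((N-1)(N-3)\varrho^{-3}+6(N-3)\varrho^{-5}+15\varrho^{-7}\big).
\end{aligned}
\end{equation}
Write $H(v,v')=v\cdot Hv'$ and $H[v]=H(v,\bar v)$. With $B_A=\{|x|<A\}$, define
\[
\D_A(\psi)=\int H_A[\nabla\psi]+\mathbf 1_{N\ge3}\,A^{-2}\int_{B_A}|\psi|^2,\qquad\norm\psi_X^2=\int w\,(|\psi|^2+|\nabla\psi|^2).
\]
Outside a fixed ball, $\dv(wx/\bka x)\le-\frac\kappa2w$. Integrating against $|\psi|^2$ and using $H_A\gtrsim w$, we get
\begin{equation}\label{Poinc}
\norm\psi_X^2\lesssim\norm\psi_{loc}^2+\D_A(\psi).
\end{equation}

\begin{lemma}\label{Lem-Lin}
For every $\gamma>0$ there is $A\ge1$ such that, for all $\omega\in\I'$, $\lambda\in\R$, $z\in\Z_\omega$ and $\psi\in H^1(\R^N;\C^2)$,
\[
\norm\psi_{loc}^2\le\gamma\big(\D_A(\psi)+\norm z_{L^2}^2\big)+A\norm{(\JL_\omega-i\lambda)\psi-z}^2_{H^{-1}(B_A)}+A|\Pi_\omega\psi|^2 .
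\]
\end{lemma}

\begin{proof}
Otherwise the inequality fails with $A=j$ for some $\omega_j,\lambda_j,z_j,\psi_j$, where $\norm{\psi_j}_{loc}=1$. Then $\D_j(\psi_j)$ and $z_j$ are bounded, and so is $\norm{\psi_j}_X$ by \eqref{Poinc}. The embedding of $X$ into $L^2(w^2dx)$ is compact. So along a subsequence $\omega_j\to\omega$, $z_j\to z\in\Z_\omega$, and $\psi_j\rightharpoonup\psi$ in $X$, with $\norm\psi_{loc}=1$ and $\Pi_\omega\psi=0$. We have $\nabla\psi\in L^2$. If $N\ge3$, the Sobolev inequality on $B_j$ gives $\psi\in L^{2^*}$.

The sequence $\lambda_j\psi_j$ is bounded in $H^{-1}_{loc}$ and $\psi\ne0$. So we may assume $\lambda_j\to\lambda$, and then $(\JL_\omega-i\lambda)\psi=z$. If $\lambda\ne0$, Assumption 2 applies to $\psi+z/(i\lambda)$. If $\lambda=0$, it applies to $\psi-z'$, where $z'\in\Z^g_\omega$ solves $\JL_\omega z'=z$ by \eqref{Jordan}. In both cases $\psi\in\Z_\omega^g$, which contradicts \eqref{Inj}.
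\end{proof}

\subsection{Orthogonality Conditions}

Suppose that the escape case of Theorem \ref{Thm-Main} does not occur. Then $\norm{u(t)}_{L^p}\lesssim1$. Since $|G(u)|\lesssim|u|^2+|u|^p$, the conservation laws give $\norm{u(t)}_{H^1}\lesssim1$, and $T_{\max}=\infty$.

\begin{lemma}\label{Lem-Mod}
For small $\delta$ there are $C^1$ parameters with the following properties. Set
\[
\T_k=\T_{\theta_k,\xi_k,y_k},\qquad R_k=\T_k\phi_{\omega_k},\qquad\e=u-\sum_kR_k,\qquad\e_k=\T_k^{-1}\e.
\]
Then $\omega_k\in\I'$, $|y_k-y_l|\ge D(t)-1$ for $k\ne l$, and
\begin{equation}\label{Hyp}
\Pi_{\omega_k}\e_k=0,\qquad\norm\e_{L^p}\lesssim\delta,\qquad|\xi_k|+\norm\e_{H^1}\lesssim1 .
\end{equation}
\end{lemma}

\begin{proof}
Varying the parameters of $R_k$ moves $\T_k^{-1}R_k$, with the frame $\T_k$ held fixed, in the directions $i\phi$, $ix_j\phi$, $\partial_\omega\phi$, $\partial_j\phi$. By \eqref{Inj}, the Jacobian of $(\Pi_{\omega_k}\e_k)_k$ is therefore block diagonal with uniformly invertible blocks, up to $O(\delta+e^{-\kappa/\delta})$. The implicit function theorem gives a locally unique zero, at distance $O(\delta)$ from the parameters of any point of $\mathcal M(D(t))$ within $\delta$ of $u(t)$. Two such points have close parameters, up to relabelling and to multiples of $2\pi$ in $\theta_k$. So the zero can be followed continuously in time. It is $C^1$ because $u\in C^1_tH^{-1}$.
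\end{proof}

From now on we use only the conclusions of this lemma. By interpolation, $\norm\e_{L^q}=o(1)$ for $2<q<2^*$. Define
\[
\ell^2=\sum_k\norm{\e_k}_{loc}^2,\qquad\X^2=\sum_k\norm{\e_k}_X^2,\qquad\D_A=\sum_k\D_A(\e_k),\qquad\Lambda=\ell+\delta^{\frac{m_1-1}2}\X .
\]
Then $\Lambda=o(1)$ and $\Lambda\lesssim\X$. H\"older's inequality and $\norm{w\e_k}_{L^p}\lesssim\X$ give
\begin{equation}\label{Holder}
\big\|w^2(|\e_k|^{m_1}+|\e_k|^{m_2})\big\|_{L^1\cap L^{p'}}\lesssim\delta^{m_1-1}\X,\qquad\int w^2(|\e_k|^2+|\e_k|^p)\lesssim\Lambda^2 .
\end{equation}
Let $w_k=w(\cdot-y_k)$. Put $\iota=e^{-\kappa D(t)}=e^{-\kappa/\delta}\bka t^{-2}$ if $n\ge2$, and $\iota=0$ if $n=1$. Then $w_kw_l\lesssim\iota$ for $k\ne l$. The local theory \cite{Caz} bounds $\int_t^{t+1}\norm{\nabla u}_{L^p}$ uniformly in $t$. Hence
\[
\tilde\iota:=\iota\,(1+\norm{\nabla\e}_{L^p})\in L^1(0,\infty).
\]

\subsection{Dynamic Equations}

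The remainder solves
\begin{equation}\label{Eps}
i\partial_t\e+\Delta\e+g(\e)=F:=F_0+\sum_{k=1}^nF_k,
\end{equation}
where
\begin{align*}
F_k&=-\big(i\partial_tR_k+\Delta R_k+g(R_k+\e)-g(\e)\big),\\
F_0&=\sum_k\big(g(R_k+\e)-g(\e)\big)-\big(g(u)-g(\e)\big).
\end{align*}
Set
\begin{gather*}
\sigma_k=\dot\theta_k-\xi_k\cdot\dot y_k+|\xi_k|^2-\omega_k,\qquad\nu_k=\dot y_k-2\xi_k,\\
\Mod=\sum_k\big(|\sigma_k|+|\nu_k|+|\dot\omega_k|+|\dot\xi_k|\big).
\end{gather*}
With $\phi=\phi_{\omega_k}$ and $\mathcal B_k=\sigma_k\phi+i\nu_k\cdot\nabla\phi+\dot\xi_k\cdot x\phi-i\dot\omega_k\partial_\omega\phi$, a computation gives
\begin{gather}
F_k=\T_k\mathcal B_k-\big(g(R_k+\e)-g(R_k)-g(\e)\big),\label{Fk}\\
i\partial_t\e_k-\mathcal L_{\omega_k}\e_k=\mathcal B_k+(\sigma_k+i\nu_k\cdot\nabla+\dot\xi_k\cdot x)\e_k-\mathcal N(\phi,\e_k)+\T_k^{-1}(F-F_k).\label{Epsk}
\end{gather}
By telescoping,
\[
F_0=-\sum_k\int_0^1\Big[g'\Big(\e+sR_k+\sum_{l<k}R_l\Big)-g'(\e+sR_k)\Big]R_k\,ds .
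\]
So \eqref{Point} yields
\begin{equation}\label{Fbound}
|F_k|\lesssim w_k^8\big(\Mod+|\e|+|\e|^{m_2}\big),\qquad|F_0|\lesssim\iota\sum_kw_k^4\big(1+|\e|^{m_2-1}\big).
\end{equation}
Integrate \eqref{Epsk} against $\phi$ and $\nabla\phi$, and use $\Pi_{\omega_k}\e_k=0$ to move the time derivative onto them. By \eqref{Inj} and \eqref{Holder}, $\Mod\lesssim\Lambda+\ell\,\Mod+\iota(1+\Mod)$. Therefore
\begin{equation}\label{ModEst}
\Mod\lesssim\Lambda+\iota=o(1),\qquad\norm{w_k^2(F-F_k)}_{L^1\cap L^{p'}}\lesssim\iota .
\end{equation}

\subsection{Exchange of Mass and Momentum}

Let $\rho=|\e|^2$ and $j=\im(\bar\e\nabla\e)$. Let $a$ be a real function and $b$ a real vector field, both bounded with three bounded derivatives. Then \eqref{Eps} gives
\begin{align}
\frac d{dt}\int a\rho&=2\int\nabla a\cdot j+2\int a\im(\bar\e F),\label{Mass}\\
\frac d{dt}\int b\cdot j&=\int\Big(2\nabla b:\re(\nabla\e\otimes\nabla\bar\e)-\tfrac12\rho\,\Delta\dv b-h(|\e|)\dv b\Big)\notag\\
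&\qquad+\bka{F,\,2b\cdot\nabla\e+\e\dv b}.\label{Mom}
\end{align}
These identities are justified by mollification, since $\nabla\e\in L^1_{loc}(L^2\cap L^p)$ and $F,g(\e)\in L^\infty(L^2+L^{p'})$. Let $M_k=M(\phi_{\omega_k})$. We group each source $F_k$ with the reaction of the $k$-th soliton:
\begin{align*}
\Sigma_k(a)&=2\int a\im(\bar\e F_k)+\dot M_k\,a(y_k),\\
\Gamma_k(b)&=\bka{F_k,\,2b\cdot\nabla\e+\e\dv b}+\frac d{dt}(M_k\xi_k)\cdot b(y_k).
\end{align*}

\begin{lemma}\label{Lem-Exch}
We have $|\dot\omega_k|+|\dot\xi_k|\lesssim\Lambda^2+\iota$, and
\begin{align*}
|\Sigma_k(a)|&\lesssim\norm{\nabla a}_{L^\infty}(\Lambda^2+\iota)+\norm a_{L^\infty}\iota,\\
|\Gamma_k(b)|&\lesssim\norm{\nabla b}_{L^\infty}(\Lambda^2+\iota)+\norm b_{L^\infty}\iota .
\end{align*}
\end{lemma}

\begin{proof}
We claim that if $|a|+|b|+|\nabla b|\lesssim\bka{x-y_k}$, then
\begin{equation}\label{Quad}
\Big|\int a\,\bar\e F_k\Big|+|\bka{F_k,b\cdot\nabla\e}|\lesssim\Lambda^2+\iota .
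\end{equation}
The first term is controlled by \eqref{Holder}, \eqref{Fbound} and \eqref{ModEst}. In the second we use \eqref{Fk}. After an integration by parts, $\T_k\mathcal B_k$ contributes $O(\ell\,\Mod)$. For the rest, let
\begin{equation}\label{W}
W_k=G(R_k+\e)-G(R_k)-G(\e)-\re\big(g(R_k)\bar\e\big).
\end{equation}
Since $g'$ is the Hessian of $G$,
\[
\re\Big(\big(g(R_k+\e)-g(R_k)-g(\e)\big)\nabla\bar\e\Big)=\nabla W_k-\re\big(\mathcal N(R_k,\e)\nabla\bar R_k\big).
\]
By \eqref{Point} and $|\nabla R_k|\lesssim|R_k|$, both $W_k$ and the last term are $O\big(w_k^8(|\e|^2+|\e|^p)\big)$. Another integration by parts proves \eqref{Quad}.

Now consider constant $a$ and $b$. The function $u_k=R_k+\e$ solves $i\partial_tu_k+\Delta u_k+g(u_k)=F-F_k$. By orthogonality,
\[
M(u_k)=M_k+M(\e),\qquad P(u_k)=M_k\xi_k+P(\e).
\]
Subtracting \eqref{Mass} and \eqref{Mom} from their analogues for $u_k$, we find
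\[
\Sigma_k(1)=2\int\im\big(\bar R_k(F-F_k)\big),\qquad\Gamma_k(b)=2\bka{F-F_k,\,b\cdot\nabla R_k}.
\]
These are $O(\iota)$ and $O(|b|\iota)$ by \eqref{ModEst}. Together with \eqref{Quad}, this bounds the derivatives of $M_k$ and $M_k\xi_k$, hence those of $\omega_k$ and $\xi_k$. For general $a$ and $b$, apply \eqref{Quad} to $a-a(y_k)$, $b-b(y_k)$ and $\dv b$.
\end{proof}

For one soliton we shall also use the energy.

\begin{lemma}\label{Lem-En}
Let $n=1$. There is $\delta_1>0$ such that, if $\norm{\e(t)}_{L^2}\le\delta_1$, then for all $t'$
\[
\norm{\e(t)}_{H^1}+|\omega_1(t)-\omega_1(t')|+|\xi_1(t)-\xi_1(t')|\lesssim\ell(t)+\norm{\e(t')}_{H^1}.
\]
\end{lemma}

\begin{proof}
Let $\beta$ be the sum of the two parameter differences. We have
\begin{equation}\label{MP}
M(u)=M_1+M(\e),\qquad P(u)=\xi_1M(u)+P(\e_1).
\end{equation}
So Assumption 1 gives $\beta\lesssim\delta_1\norm{\e(t)}_{H^1}+\norm{\e(t')}_{H^1}$. Freeze $\omega=\omega_1(t)$ and $\xi=\xi_1(t)$. The conserved functional $S=E-\xi\cdot P+\frac12(\omega+|\xi|^2)M$ has the critical points $\T_{\theta,\xi,y}\phi_\omega$, with a common value $S_*$. Expanding at time $t'$ gives $|S(u)-S_*|\lesssim\norm{\e(t')}_{H^1}^2+\beta^2$. At time $t$,
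\[
S(u)-S_*=\frac12\norm{\nabla\e_1}_{L^2}^2+\frac\omega2\norm{\e_1}_{L^2}^2-\int G(\e)-\int W_1\ge c\norm\e_{H^1}^2-C\ell^2,
\]
because $\int|G(\e)|\le o(1)\norm\e_{H^1}^2$ and $\int|W_1|\lesssim\Lambda^2$. Combine these bounds and take $\delta_1$ small.
\end{proof}

\section{Convergence Case}\label{Sec-Conv}

In this section we prove Theorem \ref{Thm-Main}. A Morawetz inequality bounds $\D_A$ by a fixed multiple of $\ell^2$, on time average. Lemma \ref{Lem-Lin} bounds $\ell^2$ by a small multiple of $\D_A$, for large $A$. These two bounds close directly if $N\ge3$, and after a compactness argument if $N=2$.

\subsection{First Estimates}

The following lemma controls the set where $|\e|$ is large and the nonlinearity may be focusing.

\begin{lemma}\label{Lem-Press}
Under Assumption 3(a), uniformly in $A\ge1$ and $y\in\R^N$,
\[
\int\dv\chi(x-y)\,h(|\e|)\,dx\le o(1)\int H(x-y)\big[\nabla|\e|\big]\,dx .
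\]
\end{lemma}

\begin{proof}
Let $V=|\e(\cdot+y)|$. For $z\in\frac1N\mathbb Z^N$, let $Q_z$ be a unit cube centred at $z$ with one edge parallel to $z$. These cubes cover $\R^N$ with bounded overlap. Let $\nabla'$ be the gradient orthogonal to that edge. For a unit vector $e$ orthogonal to the edge and $x\in Q_z$, we have $|e\cdot x|\lesssim1$, so
\[
e\cdot H^{-1}e=\bka{x/A}\big(1+A^{-2}(e\cdot x)^2\big)\lesssim\bka{z/A}.
\]
Hence, on $Q_z$,
\begin{equation}\label{Tang}
0<\dv\chi\lesssim\bka{z/A}^{-1},\qquad\bka{z/A}^{-1}|\nabla'V|^2\lesssim H[\nabla V].
\end{equation}
Since $p<2^*$, we can fix $r$ with $\max\{2,\,p-2,\,\frac12(N-1)(p-2)\}<r<1+\frac{2^*}2$. Let $Q'$ be a slice of $Q_z$ orthogonal to the edge. Integration in the normal direction gives
\[
\norm V_{L^r(Q')}^r\le r\norm V_{L^{2r-2}}^{r-1}\norm{\nabla V}_{L^2}=o(1).
\]
So the mean $\bar V$ of $V$ over $Q'$ is at most $s_0/2$, and $h(V)\le C|V-\bar V|^p$ on $Q'$. Define $q<\infty$ by $\frac2q=1-\frac{p-2}r$. Then $\frac12-\frac1q<\frac1{N-1}$, and the H\"older and Poincar\'e--Sobolev inequalities give
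\[
\int_{Q'}|V-\bar V|^p\le\norm{V-\bar V}_{L^r(Q')}^{p-2}\norm{V-\bar V}_{L^q(Q')}^2\le o(1)\int_{Q'}|\nabla'V|^2 .
\]
Integrate over the slices, use \eqref{Tang}, and sum over $z$.
\end{proof}

Define the mass and momentum measures, and their interaction, by
\begin{gather*}
\mu=\rho\,dx+\sum_kM_k\delta_{y_k},\qquad\pi=j\,dx+\sum_kM_k\xi_k\delta_{y_k},\\
I_A=\iint\chi_A(x-y)\cdot d\pi(x)\,d\mu(y).
\end{gather*}
Then $|I_A|\lesssim A$. The derivative of $I_A$ involves
\begin{align*}
\mathcal S_A&=\sum_{k,l}M_kM_l\,H(y_k-y_l)[\xi_k-\xi_l],\\
\Q_A&=\iint\Big(\rho(y)H[\nabla\e(x)]-H\big(j(x),j(y)\big)\Big)\,dx\,dy,
\end{align*}
where $H=H_A(x-y)$ in double integrals. Expanding the squares shows that
\begin{equation}\label{Qsq}
4\Q_A=\iint H\big[\e(y)\nabla\e(x)-\e(x)\nabla\e(y)\big]+H\big[\bar\e(y)\nabla\e(x)+\e(x)\nabla\bar\e(y)\big].
\end{equation}
Also $H[\nabla\e]=H[\nabla|\e|]+H[j/|\e|]$, so the Cauchy--Schwarz inequality gives
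\begin{equation}\label{Qlow}
\Q_A\ge\iint\rho(y)\,H\big[\nabla|\e|(x)\big].
\end{equation}

\begin{proposition}\label{Prop-Mor}
There are $c_0,C_0>0$ such that, for small $\delta$ and all $A\ge1$,
\[
\dot I_A\ge c_0\D_A+\Q_A+\tfrac12\mathcal S_A-C_0\ell^2-CA\tilde\iota+\mathcal R_A .
\]
If $N=2$, then $\mathcal R_A=-CA^{-2}\norm\e_{L^2}^2$. If $N\ge3$, then
\[
\mathcal R_A=cA^{-2}\iint_{|x-y|<A}\rho(x)\rho(y),
\]
with the additional term $-o(1)\norm\e_{L^{2^*}}^2$ under Assumption 3(b).
\end{proposition}

\begin{proof}
At a given time, freeze
\[
a(y)=\int\chi(x-y)\cdot d\pi(x),\qquad b(x)=\int\chi(x-y)\,d\mu(y).
\]
Then $\dot I_A=\frac d{dt}\int a\,d\mu+\frac d{dt}\int b\cdot d\pi$. Moreover $\nabla a=-H*\pi$ and $\nabla b=H*\mu$, so
\[
|a|+|b|\lesssim A,\qquad|\nabla a|+|\nabla b|\lesssim1 .
\]
We use \eqref{Mass}, \eqref{Mom} and $\dot y_k=2\xi_k+\nu_k$. The source terms are $\sum_k(\Sigma_k(a)+\Gamma_k(b))$ and the contribution of $F_0$. By Lemma \ref{Lem-Exch} and \eqref{Fbound}, they are $O(\Lambda^2+A\tilde\iota)$. In the remaining terms we use
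\[
H[\nabla\e]-2H(j,\xi_k)+\rho H[\xi_k]=H[(\nabla-i\xi_k)\e],
\]
and obtain
\begin{align*}
\dot I_A={}&2\Q_A+2\sum_kM_k\int H[\nabla\e_k]+\mathcal S_A\\
&-\sum_kM_k\int H\big(\nu_k,\im\bar\e_k\nabla\e_k\big)+\sum_{k,l}M_kM_l\,H(y_k-y_l)(\nu_k,\xi_k-\xi_l)\\
&-\iint\Big(\tfrac12\rho(x)\,\Delta\dv\chi(x-y)+h(|\e(x)|)\dv\chi(x-y)\Big)dx\,d\mu(y)\\
&+O(\Lambda^2+A\tilde\iota).
\end{align*}
Since $H\le\mathrm{Id}$, the second line is at least
\[
-\frac12\sum_kM_k\int H[\nabla\e_k]-\frac12\mathcal S_A-C\sum_k|\nu_k|^2,
\]
and $|\nu_k|^2\lesssim\Lambda^2+\iota$.

If $N\ge3$, \eqref{Bilap} shows that $-\Delta\dv\chi\ge cA^{-2}\mathbf 1_{B_A}$. This supplies the zero-order part of $\D_A$ and the positive part of $\mathcal R_A$. If $N=2$, we use $|\Delta\dv\chi|\lesssim A^{-2}$.

Under Assumption 3(a), the term in $h$ is absorbed by the first line, by Lemma \ref{Lem-Press}, \eqref{Qlow} and $H[\nabla|\e_k|]\le H[\nabla\e_k]$. Under 3(b), $|g(z)|$ is bounded by a sum of two powers $|z|^m$ with $2<\frac N2(m-1)<2^*$. H\"older's inequality then gives
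\begin{equation}\label{CaseB}
\norm{g(\e)}_{L^{2N/(N+2)}}\le o(1)\norm\e_{L^{2^*}},\qquad\int|h(|\e|)|\le o(1)\norm\e_{L^{2^*}}^2 .
\end{equation}
Finally, $\Lambda^2\lesssim\ell^2+o(1)\D_A$ by \eqref{Poinc}.
\end{proof}

\subsection{Improved Estimates}

\begin{proposition}\label{Prop-Loc}
There are $A_0,T\ge1$ such that the following holds for small $\delta$. Let $\varpi>0$ be a weight on $[t_1,t_2]$ with $\varpi(t)\le2\varpi(t')$ for $|t-t'|\le4T$. Let $J$ be the set of points of $[t_1,t_2]$ within $4T$ of an endpoint. Then
\[
2C_0\int_{t_1}^{t_2}\varpi\,\ell^2\le\frac{c_0}2\int_{t_1}^{t_2}\varpi\,\D_{A_0}+C\int_{t_1}^{t_2}\varpi\,\iota+C\int_J\varpi\,\ell^2 .
\]
\end{proposition}

\begin{proof}
Let $\gamma>0$, and let $A$ be given by Lemma \ref{Lem-Lin}. In this proof $o(1)$ refers to $\delta\to0$ with $A$ and $T$ fixed. Consider a window $\{|t-s|\le2T\}$, and put $\omega_*=\omega_k(s)$, $\phi_*=\phi_{\omega_*}$. By \eqref{ModEst}, $\omega_k-\omega_*=o(1)$ on the window. We rewrite \eqref{Epsk} as
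\[
\partial_t\e_k=\JL_{\omega_*}\e_k+z+r,\qquad z=(\nu_k\cdot\nabla\phi_*,\,-\sigma_k\phi_*)\in\Z_{\omega_*},
\]
and claim that
\[
\norm z_{L^2}\lesssim\X+\iota,\qquad\norm r_{H^{-1}(B_A)}+|\Pi_{\omega_*}\e_k|\le o(1)\X+C_A\iota .
\]
The first bound is \eqref{ModEst}. Every error made in replacing $\omega_k$ by $\omega_*$ is $o(1)(\X+\iota)$. The terms $\dot\xi_k\cdot x\phi$ and $\dot\omega_k\partial_\omega\phi$ are $O(\Lambda^2+\iota)$ by Lemma \ref{Lem-Exch}. The next term in \eqref{Epsk} is at most $C_A\Mod\,\X$. The last two are controlled in $L^{p'}(B_A)\subset H^{-1}(B_A)$ by \eqref{Holder} and \eqref{ModEst}. This proves the claim.

Let $0\le\zeta\le1$ be supported in the window, equal to $1$ for $|t-s|\le T$, with $|\dot\zeta|\lesssim1/T$. Let $\psi(\lambda)$ be the Fourier transform in time of the $\R^2$-valued function $\zeta\e_k$. Then
\[
(\JL_{\omega_*}-i\lambda)\psi+\widehat{\zeta z}=-\widehat{\zeta r}-\widehat{\dot\zeta\e_k}.
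\]
Apply Lemma \ref{Lem-Lin} for each $\lambda$. All its terms are Hermitian forms, so Plancherel's theorem and \eqref{Poinc} give, after summing over $k$,
\[
\int_{s-T}^{s+T}\ell^2\le\big(C\gamma+C_AT^{-2}+o(1)\big)\int_{s-2T}^{s+2T}(\ell^2+\D_A)+C_A\int_{s-2T}^{s+2T}\iota .
\]
Choose $\gamma$ small, which fixes $A_0=A$, then $T$ large, then $\delta$ small. The factor on the right is then as small as we wish. Cover $[t_1,t_2]\setminus J$ by consecutive intervals $[s-T,s+T]$ whose doubles lie in $[t_1,t_2]$. Almost every point is in at most two of the doubles. Insert the weight, sum, and absorb the term in $\ell^2$.
\end{proof}

From now on $A_0$ and $T$ are fixed.

\subsection{Conclusions for $N\ge3$}

Integrate Proposition \ref{Prop-Mor} over $[0,t]$ with $A=A_0$, and use Proposition \ref{Prop-Loc} with $\varpi=1$. Since $I_{A_0}$ is bounded and $\tilde\iota$ is integrable, under Assumption 3(a) we obtain
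\begin{equation}\label{Int}
\int_0^\infty\Big(\X^2+\iint_{|x-y|<1}\rho(x)\rho(y)\Big)dt<\infty .
\end{equation}

Under 3(b), \eqref{Holder}, \eqref{Fbound} and \eqref{ModEst} give $\norm F_{L^{2N/(N+2)}}\lesssim\X+\iota$. We apply the endpoint Strichartz estimate for the free equation \cite{KT} to \eqref{Eps}. By \eqref{CaseB} the term $g(\e)$ is absorbed, and
\[
\int_0^t\norm\e_{L^{2^*}}^2\lesssim1+\int_0^t\X^2 .
\]
So the extra term in $\mathcal R_A$ is absorbed too, and \eqref{Int} holds. It follows that $F-g(\e)\in L^2(0,\infty;L^{2N/(N+2)})$. Hence $e^{-it\Delta}\e(t)$ converges in $L^2$.

In both cases, Lemma \ref{Lem-Exch} and \eqref{Int} give $\dot\omega_k,\dot\xi_k\in L^1$, and \eqref{ModEst} gives $\nu_k\in L^2$. This proves the statements on the parameters. Let $a\ge0$ be a bump function supported in $B_{1/2}$. By \eqref{Mass}, the function $t\mapsto\sup_y\int a(x-y)\rho\,dx$ is Lipschitz. By \eqref{Int} it is square integrable, so it tends to zero. A sequence that is bounded in $H^1$, and whose mass on unit balls tends to zero uniformly, tends to zero in $L^q$ for $2<q<2^*$ \cite{Lions}. This proves Theorem \ref{Thm-Main} for $N\ge3$.

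\subsection{Conclusions for $N=2$}

Now $\mathcal R_A$ has the wrong sign, and we let $A$ depend on time. We take $\delta$ so small that the preceding estimates also hold with $n=1$ and the same constants in \eqref{Hyp}. In this subsection $o(1)$ refers to the limit under discussion.

\emph{A bound on late time intervals.} We have $\partial_A(\chi_A/A)=-A^{-2}Hx$ and $H[x]\le A^2$. Since this kernel is odd,
\[
\partial_A\frac{I_A}A=-\frac1{2A^2}\iint H\big(x-y,\ d\pi(x)\,d\mu(y)-d\mu(x)\,d\pi(y)\big).
\]
Note that
\[
j(x)\rho(y)-\rho(x)j(y)=\im\Big(\bar\e(x)\bar\e(y)\big(\e(y)\nabla\e(x)-\e(x)\nabla\e(y)\big)\Big).
\]
So \eqref{Qsq} and the Cauchy--Schwarz inequality give
\[
|\partial_A(I_A/A)|\lesssim A^{-1}(\Q_A+\D_A+\mathcal S_A)^{1/2}.
\]
Let $A(t)^2\ge A_0^2+16T$ have Lipschitz constant at most $4$. Then $|\dot A|\le2/A$, the weight $\varpi=1/A$ is admissible, and $\D_{A_0}\le\D_A$. Propositions \ref{Prop-Mor} and \ref{Prop-Loc}, with Young's inequality, give
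\begin{equation}\label{Almost}
c\int_{t_1}^{t_2}\frac{\D_A+\Q_A+\ell^2}A\le\Big[\frac{I_A}A\Big]_{t_1}^{t_2}+C\int_{t_1}^{t_2}\big(A^{-3}+\tilde\iota\big)+\frac C{A(t_1)}+\frac C{A(t_2)} .
\end{equation}
First take $A=\sqrt t$. The bounded function $I_{\sqrt t}/\sqrt t$ is then nondecreasing up to an error that vanishes as $t_1\to\infty$. So it has a limit. Next, for $t_j\to\infty$ and large $B$, take
\[
A(t)^2=\min\{t,\ B^2+4|t-t_j|\}\quad\text{on }[t_j/2,\,2t_j].
\]
At both endpoints $A=\sqrt t$, so the right side of \eqref{Almost} is at most $C/B+o(1)$. For $|t-t_j|\le B^2$ and large $j$ we have $B\le A\le3B$. Therefore
\begin{equation}\label{Late}
\limsup_{j\to\infty}\int_{|t-t_j|\le B^2}(\D_B+\Q_B+\ell^2)\,dt\le C,\qquad C\text{ independent of }B.
\end{equation}

\emph{A limiting solution.} Suppose that $\norm{\e(t)}_{L^q}\not\to0$. By \cite{Lions} there are $t_j\to\infty$ and $x_j$ such that $\e(t_j,x_j+\cdot)$ has a nonzero weak limit. Pass to a subsequence along which, for every $t\in\R$, weakly in $H^1$,
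\[
u(t_j+t,x_j+\cdot)\rightharpoonup v(t),\qquad\e(t_j+t,x_j+\cdot)\rightharpoonup\eta(t).
\]
By local compactness and uniqueness, $v$ is a global $H^1$ solution of \eqref{NLS}, and $\eta(0)\ne0$. Since $D(t)\to\infty$, we may assume that one of two cases occurs.

(i) $|x_j-y_k(t_j)|\to\infty$ for all $k$. Then $v=\eta$. By \eqref{Qsq}, $\Q_B$ is weakly lower semicontinuous. Letting $j\to\infty$ and then $B\to\infty$ in \eqref{Late}, we find
\[
\int_\R\big(M(v)\norm{\nabla v}_{L^2}^2-|P(v)|^2\big)dt<\infty .
\]

(ii) $x_j-y_k(t_j)$ converges for one $k$. The parameters are Lipschitz, so after translation they converge along a subsequence. Thus $v=\T_{\theta,\xi,y}(\phi_\omega+\eta_1)$, with $\eta=\T_{\theta,\xi,y}\eta_1$, satisfies \eqref{Hyp} on $\R$ with $n=1$. From \eqref{Late},
\begin{equation}\label{Eta}
\int_\R\big(\norm{\nabla\eta_1}_{L^2}^2+\norm{\eta_1}_{loc}^2\big)dt<\infty .
\end{equation}

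\emph{The limit carries no radiation.} For this step, apply a Galilean transformation so that $P(v)=0$. It does not change $\eta_1$. In case (i), $\norm{\nabla\eta}_{L^2}\in L^2(\R)$. The same holds in case (ii), because \eqref{MP} gives $|\xi|\lesssim\norm{\nabla\eta_1}_{L^2}$. There $\dot y=2\xi+\nu\in L^2(\R)$ as well, so $y(t)=o(|t|^{1/2})$.

Let $L\to\infty$. Let $\zeta$ be a smooth function that vanishes on $B_{1/2}$ and equals $1$ outside $B_1$. The local mass law gives, for $|t|\le2L^2$,
\[
\Big|\frac d{dt}\norm{\zeta(\cdot/L)v}_{L^2}\Big|\lesssim L^{-1}\norm{\nabla v}_{L^2(|x|>L/2)}\lesssim L^{-1}\big(\norm{\nabla\eta}_{L^2}+e^{-cL}\big).
\]
The integral of the right side over $|t|\le2L^2$ is $o(1)$. So $\norm{\eta(t)}_{L^2(|x|>L)}=o(1)$ on this interval. Each of the intervals $\pm[L^2,2L^2]$ contains a time at which $L\norm{\nabla\eta}_{L^2}=o(1)$. By Poincar\'e's inequality,
\[
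\norm\eta_{L^2}\lesssim L\norm{\nabla\eta}_{L^2}+\norm\eta_{L^2(|x|>L)}.
\]
Hence $\norm{\eta(\tau_j^\pm)}_{H^1}\to0$ for some $\tau_j^\pm\to\pm\infty$. In case (i), this contradicts conservation of mass.

\emph{Rigidity in case (ii).} By Lemma \ref{Lem-Exch} and \eqref{Eta}, $\omega(t)$ converges as $t\to\pm\infty$. By \eqref{MP} so does $\norm{\eta(t)}_{L^2}$, and its limits must be zero. Lemma \ref{Lem-En}, with $t'=\tau_j^+\to\infty$, gives $\norm{\eta(t)}_{H^1}\lesssim\norm{\eta_1(t)}_{loc}$ for large $|t|$. Thus $\int_\R\norm\eta_{L^2}^2<\infty$.

Apply Propositions \ref{Prop-Mor} and \ref{Prop-Loc} to $v$ on $[\tau_j^-,\tau_j^+]$, with $\iota=0$ and a constant $A\ge A_0$. For one soliton $|I_A|\lesssim A\norm\eta_{H^1}^2$, so the boundary terms tend to zero. By \eqref{Eta}, so does the integral over $J$. We obtain
\[
\frac{c_0}2\int_\R\D_{A_0}(\eta_1)\,dt\le CA^{-2}\int_\R\norm\eta_{L^2}^2\,dt .
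\]
Letting $A\to\infty$ gives $\eta=0$, a contradiction. Theorem \ref{Thm-Main} is proved.\qed

\section{Escape Case}\label{Sec-Esc}

In this section we prove Theorem \ref{Thm-One}. We show that a small perturbation of one soliton cannot grow in $H^1$ unless it grows locally.

Suppose that $u=R_1+\e$ satisfies \eqref{Hyp} and that $\norm\e_{H^1}$ is small. We claim that
\begin{equation}\label{Dist}
\ell\lesssim d(u).
\end{equation}
Take any parameters for which $d':=\norm{\T_{\theta',\xi',y'}^{-1}u-\phi_{\omega'}}_{loc}\le\ell$. Then $\T_{\theta',\xi',y'}^{-1}R_1$ is within $2\norm\e_{L^2}$ of $\phi_{\omega'}$ in the local norm. Distant translates and large boosts of a soliton tend weakly to zero. So the distance $\beta$ between the two sets of parameters is small. With $R'=\T_{\theta',\xi',y'}\phi_{\omega'}$, write
\[
\e_1=\T_1^{-1}(R'-R_1)+\T_1^{-1}(u-R').
\]
The two terms have local norms $O(\beta)$ and $O(d')$. Applying $\Pi_{\omega_1}$ and using \eqref{Inj}, we get $\beta\lesssim d'$. Hence $\ell\lesssim d'$, which proves \eqref{Dist}.

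Now assume that $d(u(t))<2\alpha$ on $[0,T_{\max})$. The quantity
\[
\norm{\e(t)}_{H^1}+|\omega_1(t)-\omega_0|+|\xi_1(t)|
\]
is $O(\alpha)$ at $t=0$. While it stays below a fixed small constant, the decomposition persists, and Lemma \ref{Lem-En} with $t'=0$ and \eqref{Dist} bound it by $C\alpha$. By continuity, this bound holds up to $T_{\max}$. So $u(t)$ stays within $C\alpha$ of the translates and phase rotations of $\phi_{\omega_0}$. For small $\bar\alpha$, this excludes the escape case of Theorem \ref{Thm-Main}. Orbital stability excludes it directly, for all data close enough to $\phi_{\omega_0}$.\qed

\section{A Double-Power Example}\label{Sec-Ex}

We prove Proposition \ref{Prop-Ex} by perturbation from the ground state $Q_0$ of $\Delta Q-Q+Q^3=0$ in $\R^3$. We use one known fact: \emph{Assumption 2 holds at $Q_0$.} The kernel of its linearized operator is described in \cite{Sch}. That paper also derives the absence of nonzero eigenvalues in $i[-1,1]$, and of threshold resonances, from the gap property of $L_\pm$. This property is proved in \cite{CHS} for radial functions and in \cite{LY} in general. Embedded eigenvalues are excluded in \cite{LY}, and also in \cite[Theorem 1.1]{Kim}.

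Assumption 3(a) holds because $h(s)=\frac12s^4-\frac{m-1}{m+1}s^{m+1}$.

\emph{Assumption 1.} With $\phi_\omega=\sqrt\omega\,Q_a(\sqrt\omega\,x)$ and $a=\omega^{(m-3)/2}$, equation \eqref{Sol} becomes
\[
Q_a=(1-\Delta)^{-1}\big(Q_a^3-a|Q_a|^{m-1}Q_a\big).
\]
The right side is a $C^1$ map on the continuous radial functions with norm $\norm{e^{|x|/2}v}_{L^\infty}$. Its derivative at $(0,Q_0)$ is compact, and does not have the eigenvalue $1$, because $L_+$ has no radial kernel. The implicit function theorem gives a $C^1$ curve $Q_a$ for small $a\ge0$. It is positive on the ball $\{Q_0\ge\frac12\}$. Outside this ball $|Q_a|<1$, so $Q_a>0$ by the maximum principle. Finally, $M(\phi_\omega)=\omega^{-1/2}M(Q_a)$ has derivative $\omega^{-3/2}\big(-\frac12M(Q_0)+O(a)\big)<0$.

\emph{Assumption 2.} We work in the rescaled variables. Suppose that it fails for a sequence $a_j\to0$, with solutions $\psi_j$ and values $\lambda_j$. We may assume that each $\psi=\psi_j$ satisfies
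\begin{equation}\label{Symp}
\norm\psi_{loc}=1,\qquad\int\psi_2\,\partial_\omega\phi=0,\qquad\int\psi_1\,x\phi=0 .
\end{equation}
Indeed, if $\lambda_j\ne0$, testing the equation against $\phi$ and $\nabla\phi$ gives $\int\psi_1\phi=0$ and $\int\psi_2\nabla\phi=0$. The last two conditions then follow from \eqref{Jordan}. If $\lambda_j=0$, we arrange them by subtracting an element of $\Z$.

The functions $\psi^\pm=\psi_1\pm i\psi_2$ solve $(-\Delta+1\pm\lambda_j)\psi^\pm=q^\pm$ with $|q^\pm|\lesssim w^8|\psi|$. Pohozaev's identity reads
\[
\norm{\nabla\psi^\pm}_{L^2}^2=\bka{q^\pm,\ x\cdot\nabla\psi^\pm+\tfrac32\psi^\pm}.
\]
To justify it, test against $b\cdot\nabla\psi^\pm+\frac12\psi^\pm\dv b$, where $b$ is $x$ cut off at radius $L$. The zero-order term drops out, and the errors tend to zero because $\nabla\psi\in L^2$ and $\psi\in L^6$. So $\psi_j$ is bounded in $\dot H^1\subset L^6$. As in Lemma \ref{Lem-Lin}, $\lambda_j$ is bounded, and a subsequence converges to a solution at $a=0$ that satisfies \eqref{Symp}. This limit belongs to $\Z$, and then \eqref{Symp} is impossible.\qed

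\end{document}
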